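\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\cG{{\mathcal G}}\def\cD{{\mathcal D}}\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}\def\cP{{\mathcal P}}\def\cA{{\mathcal A}}
\def\cR{{\mathcal R}}\def\cJ{{\mathcal J}}
\def\wM{\widetilde M}\def\hg{\widehat g}
\def\bY{{\mathbf Y}}\def\bB{{\mathbf B}}\def\one{{\mathbf 1}}
\def\ep{\varepsilon}\def\lan{\langle}\def\ran{\rangle}
\def\Sc{\operatorname{Sc}}\def\Ric{\operatorname{Ric}}
\def\dv{\operatorname{div}}\def\tr{\operatorname{tr}}

\begin{document}

\title[Leafwise PSC and classifying spaces]{Leafwise positive scalar curvature and the classifying space of a foliation}
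\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a foliation of a closed manifold $M$ of dimension $n\geq4$, and let $\cG$ be a Hausdorff \'etale groupoid defining $F$, for instance its holonomy groupoid if that is Hausdorff. Suppose that $F$ has a metric of positive scalar curvature along the leaves. We prove, with no spin hypothesis, that the classifying map $M\to B\cG$ is zero on rational cohomology in degrees $n-1$ and $n$, and that it factors up to homotopy through a complex of dimension $n-2$ when $\cG$ is torsion-free. In particular, all secondary characteristic classes of $F$ vanish in these degrees. When $\cG$ is torsion-free and $F$ or $M$ is spin, we prove that the Dirac class vanishes integrally in the twisted real $K$-homology of $B\cG$, before any index map is applied. Both results come from a deformation of the leafwise metric which is driven by the Fisher information of a heat flow on the groupoid. We also give an application to spaces of leafwise positive scalar curvature metrics.
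\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we study the topological consequences of positive scalar curvature (PSC) along the leaves of a foliation $F$ of a closed manifold $M$. The first obstruction is due to Connes \cite{C86}. If $F$ is spin and has leafwise PSC, and $M$ is oriented, then $\lan\widehat A(F)\,\omega,[M]\ran=0$ for every $\omega$ in the ring generated by the Pontryagin classes of the normal bundle and the secondary classes of $F$. Zhang \cite{Z17} and Su and Yi \cite{SuY25} obtained obstructions when $M$, rather than $F$, is spin. Benameur and Heitsch refined the numerical obstructions to classes in Haefliger cohomology \cite{BH19}. In \cite{BH24} they carried the relative index theory of Gromov and Lawson \cite{GL83} over to foliations, with the aim of showing that the higher terms of these classes contain information about the space of leafwise PSC metrics.

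These results have two limitations. They need a spin structure, and they concern the image of the fundamental class under an index map rather than the class itself. The second limitation is real, since the reduced Baum--Connes map need not be injective \cite{O26d}.

For a foliation with a single leaf, both limitations were removed very recently. The preprints \cite{O26a,O26b,O26c} show that closed PSC manifolds are rationally inessential and have bounded Urysohn width in codimension two. Building on them, Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} proved that the Dirac class of a closed spin PSC manifold vanishes in $KO^\Gamma_n(\underline E\Gamma)$, where $\Gamma=\pi_1M$.

Here we remove both limitations for foliations. Let $\dim M=n$, and let $\cG$ be a Hausdorff \'etale groupoid which defines $F$. This includes the standing hypothesis of \cite{BH24} that the holonomy groupoid be Hausdorff. Denote by $\kappa:M\to B\cG$ the classifying map. Precise definitions are in Section \ref{setup}.

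\medskip\noindent{\bf Theorem \ref{compress}} {\em Suppose that $n\geq4$ and that $F$ has leafwise PSC. Then $\kappa^*$ is zero on $H^j(B\cG;\Q)$ for $j\geq n-1$. If $\cG$ is torsion-free, $\kappa$ factors up to homotopy through a complex of dimension at most $n-2$.}

\medskip
Thus, for example, the Godbillon--Vey class of such a foliation vanishes whenever $\dim F\leq\operatorname{codim}F+2$, whether or not anything is spin. When a spin structure is present, it gives a class in the twisted $KO$-homology of $B\cG$. For spin $F$ this is the real form of the geometric cycle which Baum and Connes \cite{BC00} assemble to the longitudinal index.

\medskip\noindent{\bf Theorem \ref{dirac}} {\em Suppose that $\cG$ is torsion-free, that $F$ or $M$ is spin, and that $F$ has leafwise PSC. Then the Dirac class is zero in the twisted $KO$-homology of $B\cG$.}

\medskip
Both theorems rest on Theorem \ref{deform}, which holds for every leafwise metric. It says that one can enlarge the metric, with an arbitrarily small loss of weighted scalar curvature, until the groupoid carries probability measures of fixed compact support which are almost constant along the leaves. In \cite{MWXYZ} the metric is enlarged on the universal cover, one coordinate at a time, and the result is not invariant under the group. Our enlarged metric lives on $M$ itself. This is what allows us to control the transverse geometry.

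The following formal computation explains the proof, but is not used in it. Let a family $U$ of probability measures evolve by the leafwise heat equation, and let the metric grow at $2C$ times the Fisher metric of $U$. The Ricci terms in the variation of Perelman's weighted scalar curvature $S$ and in Bochner's formula then cancel. Modulo a divergence, one finds
$$\partial_t(S-CI)\geq 2C^2I^2/\dim F,$$
where $I$ is the Fisher information. This gain pays for increasing $C$ slowly to infinity. It also pays for the production of entropy, which is again $I$. So the measures become almost constant without spreading out. We do not know that this flow exists. We replace it by a discrete scheme whose errors do not depend on the geometry of the evolving metric.

Several ingredients are borrowed. The weighted scalar curvature is from \cite{P02}. Enlarging a metric by a graph of prescribed mean curvature goes back to Schoen and Yau \cite{SY81}, and was developed in \cite{O26a,O26b,O26c,MWXYZ}. Proposition \ref{graph} is a version for forms which are not closed. The cancellation of Ricci terms is familiar from coupled Ricci flows \cite{M12}. Entropy as a measure of almost invariance is classical for random walks \cite{KV83}, and Fisher metrics of heat kernels are studied in \cite{CK26}. Theorem \ref{compress} uses the width theorem of the preprint \cite{O26c}. The other two theorems do not.

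In Section \ref{apps} we apply these results to characteristic classes and to spaces of leafwise PSC metrics.

\section{The Setup}\label{setup}

Denote by $M$ a closed manifold of dimension $n$, and by $F$ a smooth foliation of dimension $p\geq1$ and codimension $q$. Let $\cG\rightrightarrows T$ be a Hausdorff, second countable, \'etale Lie groupoid with $\dim T=q$. We say that $\cG$ \emph{defines} $F$ if we are given a principal right $\cG$-bundle $\pi:\wM\to M$ whose anchor $\wM\to T$ is a submersion with kernel $\pi^*TF$. We assume this throughout.

The holonomy and monodromy groupoids, restricted to a complete transversal, are examples when they are Hausdorff. So is the transformation groupoid of a flat bundle, and so is $\pi_1M$ when $q=0$. If $\cG$ defines $F$, so does $\cG\times\pi_1M$. We call $\cG$ \emph{torsion-free} if its isotropy groups are. The classifying space $B\cG$, the fat realization of the nerve, has the homotopy type of a CW complex. The bundle $\wM$ is classified by a map $\kappa:M\to B\cG$, see \cite{Ha84}. The tangent bundle of $T$ induces a bundle $\nu$ on $B\cG$, and $\kappa^*\nu\cong TM/TF$.

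Until Section \ref{ambient}, all tensors, and the operators $d$ and $\nabla$, are taken along the leaves. All objects are smooth along the leaves, with all leafwise derivatives continuous on $M$ or $\wM$. We fix a leafwise metric $g_0$.

Cover $M$ by foliation charts $O_i\cong D^p\times D^q$, $1\leq i\leq k$, over which $\pi$ has sections $s_i$. Then $\pi^{-1}(O_i)\cong D^p\times T_i$, with $T_i\to D^q$ \'etale. So along each leaf, $E_x=\ell^2(\pi^{-1}(x))$ is a flat Hilbert bundle whose holonomy permutes the basis. A compactly supported function $U$ on $\wM$ is a section of $E$, with components $U_\gamma$, $\gamma\in\pi^{-1}(x)$. Since $\wM$ is Hausdorff, the support of $U$ lies, locally over $M$, in a bounded number of disjoint sheets. Hence the sums over $\gamma$ which occur below are continuous on $M$.

Choose smooth $\chi_i\geq0$ compactly supported in $O_i$, with $\sum\chi_i^2=1$, and set $K_0=\max\sum|d\chi_i|^2_{g_0}$. On $T_i$ choose a locally finite family of smooth functions $\zeta_{ij}$ with $\sum_j\zeta_{ij}^2=1$. We require that their supports be compact, have multiplicity at most $q+1$, and lie in open sets which inject into $D^q$. Denote the products $\chi_i\zeta_{ij}$ by $\xi_\alpha$. Each $\xi_\alpha$ lives on a single sheet, $\sum\xi_\alpha^2=1$, and $\sum|d\xi_\alpha|^2_{g_0}\leq K_0$. So $(\iota U)_\alpha=\lan\xi_\alpha,U\ran$ embeds $E$ isometrically in $M\times\ell^2$, with adjoint $\iota^*\sigma=\sum\sigma_\alpha\xi_\alpha$. For any metric $g\geq g_0$ and any $E$-valued $1$-form $P$,
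\begin{equation}\label{iota}
\iota^*\iota=1,\quad(d\iota^*)\iota=0,\quad|(d\iota^*)\sigma|^2\leq K_0|\sigma|^2,\quad|d\iota\wedge P|^2\leq K_0|P|^2.
\end{equation}
The second identity holds because $\sum\xi_\alpha d\xi_\alpha=0$.

A \emph{weighted metric} is a pair $(g,\cD)$, where $\cD X=\dv_gX-\beta(X)$ for a $1$-form $\beta$, not necessarily closed. Its scalar curvature is
$$S(g,\cD)=\Sc_g+2\dv_g\beta-|\beta|^2.$$
When we change $g$ and keep $\cD$, the form $\beta$ changes accordingly. For a local orthonormal frame with $[e_i,e_j]=\sum c_{ijk}e_k$, the usual formula for $\Sc_g$ becomes
\begin{equation}\label{frame}
S=-\sum\big(2e_i(\cD e_i)+(\cD e_i)^2\big)-\tfrac12\sum c_{ijk}c_{ikj}-\tfrac14\sum c_{ijk}^2 .
\end{equation}
For vector fields $V$, $X$ and $Y$, the definition of $S$ and the Ricci identity give
\begin{gather}
S(g,\cD-g(V,\cdot))=S(g,\cD)+2\cD V-|V|^2,\label{reweight}\\
\cD(\nabla_XY)=X(\cD Y)+\Ric(X,Y)+(\nabla_X\beta)(Y)+\tr(\nabla X\circ\nabla Y).\label{bochner}
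\end{gather}
On a closed Riemannian manifold, integration by parts gives
\begin{equation}\label{spectral}
\int4|d\phi|^2+\Sc_g\phi^2\;\geq\;\int S(g,\cD)\,\phi^2 .
\end{equation}

\section{Enlarging leafwise metrics}

We use two ways of enlarging a metric. The first may be arbitrarily large, but acts in only one direction at each point. It is proven in the appendix.

\begin{proposition}\label{graph}
Let $(g,\cD)$ be a weighted metric and $\omega$ a $1$-form. Let $h:(-r,r)\to\R$, $0<r\leq\infty$, be an odd diffeomorphism with $\inf h'>0$. Then there is a function $u$ on $M$ with $|u|<r$ such that
$$\cD Y=h(u),\quad\text{where}\quad B=\omega+du,\quad W=(1+|B|^2)^{1/2},\quad Y=g^{-1}B/W.$$
The metric $g'=g+B\otimes B$ has inverse $g^{-1}-Y\otimes Y$, and, with norms taken in $g$,
$$S(g',\cD)\;\geq\;S(g,\cD)+2h'(u)Y(u)+h(u)^2+\tfrac13|\nabla Y|^2-2|d\omega|^2 .$$
\end{proposition}

The second must be small, but acts in many directions at once.

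\begin{lemma}\label{small}
Let $X=(X_\gamma)$ and $Y=(Y_\gamma)$ be finite families of vector fields, with $X_\gamma$ a non-negative multiple of $Y_\gamma$. Suppose that $v=\sum X_\gamma\otimes Y_\gamma\leq\frac12g^{-1}$, and set $g'=(g^{-1}-v)^{-1}$. Then, up to an error bounded by a dimensional constant times $|\nabla v|^2$,
$$S(g',\cD)=S(g,\cD)+\cD\big(\lan\cD X,Y\ran+\lan\cD Y,X\ran\big)-\lan\cD X,\cD Y\ran+\tr(\nabla X\circ\nabla Y),$$
where each term is summed over $\gamma$.
\end{lemma}

\begin{proof}
Write $G=g'^{-1}$ and $\nabla'=\nabla+\Gamma$, and let $e^\phi$ be the ratio of the volume forms. Then $\Gamma=O(|\nabla v|)$, $\Gamma^i_{ik}=\phi_k$, $G^{jk}\Gamma^i_{jk}=-\nabla_jG^{ij}-G^{ij}\phi_j$, and $\beta'=\beta+d\phi$. Substituting in $\Ric'_{jk}=\Ric_{jk}+\nabla_i\Gamma^i_{jk}-\nabla_j\Gamma^i_{ik}+O(|\Gamma|^2)$ and in the definition of $S$ gives
$$S(g',\cD)=\lan G,\Ric\ran-\nabla_i\nabla_jG^{ij}+2\nabla_i(G^{ij}\beta_j)-G(\beta,\beta)+O(|\nabla v|^2).$$
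So, up to the stated error, $S(g',\cD)-S(g,\cD)=\cD(\cD v)-\lan v,\Ric+\nabla\beta\ran$, where $\cD v=\sum(\cD X_\gamma)Y_\gamma+\nabla_{X_\gamma}Y_\gamma$. Now apply \eqref{bochner}.
\end{proof}

\section{Three Theorems}

Our first theorem makes no assumption on the sign of the curvature.

\begin{theorem}[The Deformation Theorem]\label{deform}
For every $\ep>0$ there is a compact set $\cK\subset\wM$ with the following property. For every $\delta>0$ there are a weighted leafwise metric $(g,\cD)$, with $g\geq g_0$, and a function $w\geq0$ on $\wM$ supported in $\cK$, such that at every point of $M$,
$$S(g,\cD)\geq\Sc_{g_0}-\ep,\qquad\sum_\gamma w_\gamma=1,\qquad\sum_\gamma|dw_\gamma|_g\leq\delta .$$
\end{theorem}

It is essential that $\cK$ does not depend on $\delta$.

\begin{theorem}[The Compression Theorem]\label{compress}
Suppose that $n\geq4$ and that $F$ has leafwise PSC.
\begin{enumerate}
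\item For $j\geq n-1$, the map $\kappa^*:H^j(B\cG)\to H^j(M)$ is zero, with coefficients in $\Q$ or $\R$.
\item If $\cG$ is torsion-free, $\kappa$ factors up to homotopy through a complex of dimension at most $n-2$.
\end{enumerate}
\end{theorem}

Now let $V$ be a real vector bundle of rank $v$ on $B\cG$, and suppose that $TM-\kappa^*V$ has a spin structure. The case $V=\nu$ is Connes' hypothesis that $F$ is spin. The case $V=0$ is Zhang's hypothesis that $M$ is spin. Over a finite complex $K$ through which $\kappa$ factors, choose $V^\perp$ so that $V\oplus V^\perp$ is trivial. The total space of $\kappa^*V^\perp$ is spin, and its fundamental class maps to the reduced $KO$-homology of the Thom space of $V^\perp$. This defines the \emph{Dirac class}
$$[M]_V\in KO_{n-v}(B\cG^{-V}).$$

\begin{theorem}[The Integral Vanishing Theorem]\label{dirac}
If $\cG$ is torsion-free and $F$ has leafwise PSC, then $[M]_V=0$.
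\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item The dimension $n-2$ is optimal, as $2$-sphere bundles show. Lens spaces, with $q=0$, show that the integral statements fail in the presence of torsion.
\item For $q=0$ and $\cG=\pi_1M$, the case $j=n$ of Theorem \ref{compress}(1) is the main result of \cite{O26a}. Theorem \ref{dirac} with $V=0$ is then the torsion-free case of \cite[Theorem 1.3]{MWXYZ}, in the direction from geometry to topology.
\item We do not know whether the Hausdorff hypothesis can be removed. Without it, the Fisher information of a section need not be continuous on $M$.
\end{enumerate}
\end{remarks}

\section{Proofs of the Theorems}

\subsection{The discrete heat flow}

For a compactly supported $U$, denote by $U_{(1)}\geq U_{(2)}\geq\cdots$ its positive components in decreasing order, followed by zeros. These are continuous functions on $M$. Set $\Delta_JU=U_{(1)}-U_{(J+1)}$.

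\begin{proposition}\label{heat}
Given $\ep,\Lambda>0$, there are $a>0$ and an integer $J$ with the following property. For every $\Lambda'>0$ there are a weighted metric, with $g\geq g_0$, and a compactly supported $U$, such that
$$S(g,\cD)\geq\Sc_{g_0}-\ep+\Lambda'|dU|_g^2+\Lambda\one_{\{\Delta_JU<a/2\}} .$$
\end{proposition}

We begin by choosing the constants. Set $K_1=6K_0+3$, and
$$C(t)=C_0(1+t/t_0)^2,\qquad\varrho(t)=\frac p8\Big(\frac{\dot C+\lambda}{C}+\frac{3K_1}{t_*}\Big)^2+\frac1{t_*^2}.$$
We have $\int_0^\infty(\dot C/C)^2=4/t_0$ and $\int_0^\infty(\lambda/C)^2=\lambda^2t_0/3C_0^2$. So we may choose $C_0$ small, then $t_0\geq1$ large, then $\lambda>0$ small, so that for all large $t_*$,
\begin{equation}\label{budget}
8K_0C_0+2\lambda+\int_0^{t_*}\varrho\,dt<\ep .
\end{equation}

For small $a>0$, let $m:\R\to[a/8,3]$ be smooth, non-decreasing, constant near $\pm\infty$, concave on $[-3a/4,\infty)$, and equal to $u+a$ on $[-3a/4,1]$. Let $\ell$ be a smooth convex function which is zero on $(-\infty,a]$, with $\ell''\leq1/m$ everywhere and equality on $[2a,1]$. Then $\ell(1/k)\to\infty$ as $a\to0$. Fix $a$ so that $\lambda\ell(1/k)\geq2\Lambda$. There is then a smooth convex non-increasing $\psi\geq0$ with $|\psi'|\leq\lambda$, $\psi(0)\geq\Lambda$, and $\psi=0$ on $[\ell(1/k),\infty)$. Set $J=\lceil4\Lambda^2/(\lambda a)^2\rceil$.

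Given $\Lambda'$, fix $t_*\geq1$ so that \eqref{budget} holds and $C(t_*)/t_*\geq\Lambda'$.

Finally, for $\eta$ small and $\Lambda_1$ large, to be chosen, let $\tau$ be a smooth concave function on $[0,\infty)$ with $\tau(s)=s$ for $s\leq\Lambda_1$, $\tau$ constant for large $s$, and $s|\tau''(s)|\leq\eta$. This is possible since $\int^\infty ds/s=\infty$. For $U\in E$ and $P\in T^*F\otimes E$, define
\begin{gather*}
I(U,P)=\sum_\gamma\frac{|P_\gamma|_g^2}{m(U_\gamma)},\qquad H(U)=\sum_\gamma\ell(U_\gamma),\\
\Phi_t(U,P;g)=C(t)\,\tau(I)+\psi(H)+\lambda\sqrt{1+|U|^2}.
\end{gather*}
Here $I$ is a regularized Fisher information, and $H$ plays the role of the negative of the entropy. Note that $|P|^2/3\leq I\leq8|P|^2/a$.

A \emph{state} is a triple $(g,\cD,U)$, with $g\geq g_0$ and $U\geq-a/2$ compactly supported. To it we associate the function on $M$
$$\cL_t(g,\cD,U)=S(g,\cD)-\Phi_t(U,dU;g)-\frac{C(t)}{t_*}|dU|_g^2 .$$

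\begin{lemma}\label{step}
One can choose $\eta$ and $\Lambda_1$ so that the following holds for all sufficiently small $\mu>0$. For every $t\in[0,t_*-\mu]$ and every state, there is a second state whose $\cL_{t+\mu}$ is, at each point, at least $\cL_t$ of the first minus $\mu\varrho(t)$.
\end{lemma}

\begin{proof}
We denote by $K_2$ any constant which depends only on the choices up to and including $t_*$. In particular, it does not depend on $\tau$. The symbols $O$ and $o$ refer to $\mu\to0$, and may also depend on $\tau$. All of these are uniform in $t$, in the state, and in the point of $M$.

Write $\Phi=\Phi_t$, and denote its partial derivatives by $\Phi_U$ and $\Phi_P$. Its first and second derivatives in $(U,P)$ are $O(1)$. For the term $\psi(H)$, this follows from $\sum\ell'(U_\gamma)^2\leq2H\sup\ell''$. The $\gamma$ component of $\Phi_P$ is a bounded non-negative multiple of $P_\gamma$, and it is zero for $|P|$ large. Along a line in the direction $(\dot U,\dot P)$ we have $\dot I^2\leq K_2(I|\dot P|^2+I^2|\dot U|^2)$, and
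$$\ddot I=\sum_\gamma\frac2m\Big|\dot P_\gamma-\frac{m'}m\dot U_\gamma P_\gamma\Big|^2-\frac{m''}{m^2}|P_\gamma|^2\dot U_\gamma^2 .$$
Hence the Hessian of $\Phi$ satisfies
\begin{align}
\ddot\Phi&\geq-K_2\eta|\dot P|^2-O(|\dot U|^2),\label{hess1}\\
\ddot\Phi&\geq-\lambda\sum_\gamma\frac{\dot U_\gamma^2}{m(U_\gamma)}-K_2\eta\big(|\dot P|^2+|P|^2|\dot U|^2\big)-O(|\dot U|^2)\one_{\{\min U_\gamma<-3a/4\}}.\label{hess2}
\end{align}

\smallskip\noindent{\em Step 1: the heat step.}
Let $(g,\cD,U)$ be a state. Set
$$P=dU,\qquad\omega=\iota P,\qquad b=\frac{C(t)}{t_*(1+2K_0\mu)},\qquad\delta=b\mu.$$
Only finitely many of the forms $\omega_\alpha$ are non-zero. Number them $1,2,\dots$, and set $g^1=g$. Apply Proposition \ref{graph} successively to $(g^\alpha,\cD)$, the form $\sqrt\delta\,\omega_\alpha$, and $h(u)=u/\mu$. Write the solution as $\sqrt\delta\,\sigma_\alpha$. With $|\cdot|_\alpha$ and $\nabla^\alpha$ referring to $g^\alpha$, we obtain
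\begin{gather*}
B_\alpha=\omega_\alpha+d\sigma_\alpha,\qquad W_\alpha^2=1+\delta|B_\alpha|_\alpha^2,\qquad Y_\alpha=(g^\alpha)^{-1}B_\alpha/W_\alpha,\\
\cD Y_\alpha=\sigma_\alpha/\mu,\qquad g^{\alpha+1}=g^\alpha+\delta B_\alpha\otimes B_\alpha .
\end{gather*}
For the remaining indices these objects are zero. Denote the last metric by $\hg$, and set $\widehat S=S(\hg,\cD)$, $\bB=(B_\alpha)$, $\bY=(Y_\alpha)$, and
$$\Sigma=\iota^*\sigma,\qquad U'=U+\Sigma,\qquad\text{so that}\qquad dU'=\iota^*\bB+(d\iota^*)\sigma.$$
Define
\begin{gather*}
e=|\bB|^2_{\hg},\qquad\cA^2=\sum|\nabla^\alpha Y_\alpha|_\alpha^2,\qquad\cR^2=\sum|Y_\alpha-\omega_\alpha|_\alpha^2,\\
Q=e^2+\cA^2+\cR^2/\mu+|\sigma|^2/\mu^2,\qquad\Theta=(1+Q)^{1/2}.
\end{gather*}
By Proposition \ref{graph} and \eqref{iota},
$$\widehat S\geq S(g,\cD)+b\sum2Y_\alpha(\sigma_\alpha)+b|\sigma|^2/\mu+\tfrac13\delta\cA^2-2K_0\delta|P|_g^2.$$
We also have
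\begin{gather*}
2Y_\alpha(\sigma_\alpha)=(2W_\alpha-1)|Y_\alpha|_\alpha^2+|Y_\alpha-\omega_\alpha|_\alpha^2-|\omega_\alpha|_\alpha^2,\\
\delta(2W_\alpha-1)|Y_\alpha|_\alpha^2=(2W_\alpha-1)(1-W_\alpha^{-2})\geq\log W_\alpha^2 .
\end{gather*}
Let $y_1,\dots,y_p\in[0,1)$ be the eigenvalues of $1-\hg^{-1}g$. Then $\sum y_i=\delta e=\delta|\bY|_g^2$, and
$$\sum\log W_\alpha^2=\log\det(g^{-1}\hg)=-\sum\log(1-y_i)\geq\delta e+\delta^2e^2/2p .$$
Finally, $\sum|\omega_\alpha|^2_\alpha\leq|P|_g^2$, and \eqref{iota} gives $|dU'|^2_{\hg}\leq(1+4K_0\mu)e+(K_0+1/4\mu)|\sigma|^2$. As $C(t+\mu)\leq(1+\mu)^2C(t)$, these combine for small $\mu$ to give
\begin{equation}\label{gain}
\widehat S-\frac{C(t+\mu)}{t_*}|dU'|^2_{\hg}\;\geq\;S(g,\cD)-\frac{C(t)}{t_*}|dU|_g^2+\mu\Big(c_0Q-\frac{K_1C(t)}{t_*}e\Big),
\end{equation}
where $c_0>0$ depends only on $p$, $C_0$ and $t_*$. The gain $\mu c_0Q$ will absorb the errors below. Note that $e$, $\cA$, $\cR/\sqrt\mu$ and $|\sigma|/\mu$ are all at most $\Theta$.

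\smallskip\noindent{\em Step 2: estimates where the enlargement is small.}
From now on, norms, $\nabla$, and the identification of vectors with forms refer to $\hg$. Let $\Omega=\{e\leq2\mu^{-3/4}\}$. All estimates in this step are on $\Omega$.

There $\delta e=O(\mu^{1/4})$, so all the $g^\alpha$ agree up to a factor $1+O(\mu e)$. Since $(g^{\alpha+1})^{-1}=(g^\alpha)^{-1}-\delta Y_\alpha\otimes Y_\alpha$, we have $\nabla^{\alpha+1}-\nabla^\alpha=O(\mu|Y_\alpha||\nabla^\alpha Y_\alpha|)$. By Cauchy--Schwarz, $\nabla-\nabla^\alpha=O(\mu\sqrt e\,\cA)$, however many indices there are. Now $B_\alpha=W_\alpha g^\alpha(Y_\alpha,\cdot)$, with $W_\alpha^{-2}=1-\delta|Y_\alpha|_\alpha^2$. The tensor $W_\alpha g^\alpha-\hg$ is thus $O(\mu e)$, and its covariant derivative is $O(\mu\sqrt e\,\cA)$. It follows that, for small $\mu$,
\begin{gather*}
e\leq|\bY|^2\leq2e,\qquad|\nabla\bY|\leq2\cA,\qquad|\bY-\omega|\leq2\sqrt\mu\,\Theta,\\
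|\bB-\bY|=O(\mu e^{3/2})=O(\mu^{5/8}\Theta),\qquad|\nabla(\bB-\bY)|=O(\mu^{1/4}\Theta).
\end{gather*}
Set $Y=\iota^*\bY$, a vector field with values in $E$. We have
$$d(\iota^*\bB)=d\iota^*\wedge(\bB-\omega),\qquad\cD Y=\Sigma/\mu+\tr\big((d\iota^*)(\bY-\omega)\big),$$
where the second identity uses $(d\iota^*)\omega=0$. Therefore
\begin{equation}\label{ests}
\begin{gathered}
|Y-P|\leq2\sqrt\mu\,\Theta,\qquad|Y-dU'|=O(\mu^{5/8}\Theta),\qquad|\nabla Y|\leq K_2\Theta,\\
|dY|=O(\mu^{1/4}\Theta),\qquad|\Sigma|\leq\mu\Theta,\qquad|\Sigma-\mu\cD Y|=O(\mu^{3/2}\Theta).
\end{gathered}
\end{equation}
Since $\omega$ lies in the image of $\iota$, we also have
\begin{equation}\label{normal}
e\leq|Y|^2+|\bY-\omega|^2\leq|Y|^2+4\mu\Theta^2 .
\end{equation}

\smallskip\noindent{\em Step 3: enlarging by the Fisher metric.}
Fix a smooth $\theta_0:\R\to[0,1]$ which is $1$ on $(-\infty,1]$ and $0$ near $[2,\infty)$. Set $\theta=\theta_0(\mu^{3/4}e)$, so that $|d\theta|=O(\mu^{3/8}\Theta)$. Let $z=(U',Y)$, write $I=I(z)$, and set
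\begin{gather*}
X=\theta\Phi_P(z),\qquad X_0=\theta\Phi_U(z),\qquad v=\mu\sum X_\gamma\otimes Y_\gamma,\\
2V=\mu\lan X_0,Y\ran+\lan X,\Sigma\ran-\mu\lan\cD X,Y\ran-\mu\lan\cD Y,X\ran .
\end{gather*}
The fields $X$ and $X_0$ are $O(1)$, and $Y=O(1)$ on the support of $X$. By \eqref{ests}, $\nabla X$, $dX_0$ and $\cD Y$ are $O(\Theta)$ on $\Omega$. So is $\cD X$, because $X_\gamma=f_\gamma Y_\gamma$ with $f_\gamma$ bounded, and $\cD X_\gamma=f_\gamma\cD Y_\gamma+\dv X_\gamma-f_\gamma\dv Y_\gamma$. Hence $v=O(\mu)$, while $\nabla v$ and $V$ are $O(\mu\Theta)$. Set
$$g'=(\hg^{-1}-v)^{-1}\geq\hg,\qquad\cD'=\cD-g'(V,\cdot).$$
Lemma \ref{small} and \eqref{reweight} give
\begin{equation}\label{Schange}
\begin{split}
S(g',\cD')=\widehat S&+\cD\big(\mu\lan X_0,Y\ran+\lan X,\Sigma\ran\big)-\mu\lan\cD X,\cD Y\ran\\
&+\mu\tr(\nabla X\circ\nabla Y)+O(\mu^2\Theta^2).
\end{split}
\end{equation}

Next we estimate $\Pi=\Phi(U,P;g)-\Phi(U',dU';g')$. Where $\theta\neq1$, we have $\Theta\geq\mu^{-3/4}$, so
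$$\Pi\geq-O(1+|\Sigma|)=-o(\mu\Theta^2).$$
On $\Omega$, first note that $\Phi(U,P;g)\geq\Phi(U,P;\hg)$. Now expand both terms of $\Pi$ about $(z;\hg)$. For the first we use \eqref{hess1}, and for the second the bound on the second derivatives. The derivative of $\Phi$ with respect to the inverse metric is $\Phi_g=C\tau'(I)\sum Y_\gamma\otimes Y_\gamma/m(U'_\gamma)$. Its trace is $C\tau'(I)I$, and $v=2\mu\theta\Phi_g$. Since $dU'-P=d\Sigma$, the estimates \eqref{ests} give
$$\Pi\geq-\lan\Phi_U(z),\Sigma\ran-\lan\Phi_P(z),d\Sigma\ran+\tfrac2p\mu\theta\big(C\tau'(I)I\big)^2-\mu K_2\eta\Theta^2-o(\mu\Theta^2).$$
Write $\Pi=\theta\Pi+(1-\theta)\Pi$, and add the result to \eqref{Schange}. The terms containing $X$ and $X_0$ sum to
\begin{equation}\label{main}
\lan\cD X-X_0,\;\Sigma-\mu\cD Y\ran+\mu\tr(\nabla X\circ\nabla Y)+\mu\lan dX_0,Y\ran .
\end{equation}
The first term is $O(\mu^{3/2}\Theta^2)$. In the second we may replace the trace by $\lan\nabla X,\nabla Y\ran$, by the bound on $dY$. We then differentiate $X$ and $X_0$ by the chain rule, noting that $\Phi$ is invariant under parallel transport. We may discard $d\theta$, and replace $dU'$ by $Y$. Each of these operations costs $o(\mu\Theta^2)$. What remains of \eqref{main} is $\mu\theta$ times the sum, over an orthonormal frame $(e_i)$, of the Hessian of $\Phi$ at $z$ in the direction $(\lan Y,e_i\ran,\nabla_{e_i}Y)$.

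We estimate this by \eqref{hess2}. If $\min U'_\gamma<-3a/4$, then $|\Sigma|\geq a/4$. So there $\Theta\geq a/4\mu$, and $|Y|^2\leq2\Theta=o(\Theta^2)$. Hence \eqref{main} is at least
$$-\mu\big(\theta\lambda I+K_2\eta\Theta^2+o(\Theta^2)\big).$$

\smallskip\noindent{\em Step 4: conclusion.}
Replacing $\Phi_t$ by $\Phi_{t+\mu}$ at $(U',dU';g')$ costs at most $\mu\dot CI+o(\mu\Theta^2)$ on $\Omega$. Off $\Omega$ it costs $O(\mu)=o(\mu\Theta^2)$. Combining this with \eqref{gain} and Step 3, we get
$$\cL_{t+\mu}(g',\cD',U')-\cL_t(g,\cD,U)\geq\mu\big(c_0Q+\cJ-K_2\eta\Theta^2-o(\Theta^2)\big),$$
where
$$\cJ=\one_\Omega\Big(\tfrac2p\big(\theta C\tau'(I)I\big)^2-(\dot C+\lambda)I\Big)-\frac{K_1C}{t_*}e .$$
Where $e\leq\mu^{-3/4}$ and $I\leq\Lambda_1$, we have $\theta=\tau'(I)=1$. Also $e\leq3I+4\mu\Theta^2$, by \eqref{normal}. Completing the square in $CI$ gives
$$\cJ\geq-\frac p8\Big(\frac{\dot C+\lambda}C+\frac{3K_1}{t_*}\Big)^2-o(\Theta^2).$$
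Elsewhere $e\geq\min(\mu^{-3/4},a\Lambda_1/16)$ and $\cJ\geq-K_2e$. So there $\cJ+c_0e^2/2\geq0$, if $\Lambda_1$ is large and $\mu$ is small.

Fix such a $\Lambda_1$. Choose $\eta$, and then $\mu$, so small that the error terms total at most $\min(c_0/2,t_*^{-2})\Theta^2$. Since $\Theta^2=1+Q$, the required inequality follows.

It remains to restore the lower bound on $U'$. Compose $U'$ with a smooth function which is the identity on $[-a/4,\infty)$, is at least $-a/2$, and has derivative in $[0,1]$. This does not change $H$, and it does not increase $I$, $|U'|$ or $|dU'|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heat}]
Start with the state $(g_0,\dv_{g_0},U_0)$, where $U_0=\sum_i\chi_i^2\one_{s_i(O_i)}$. Its components sum to $1$, and one of them is at least $1/k$. So $\psi(H(U_0))=0$. By Cauchy--Schwarz, $I$ and $|dU_0|^2$ are at most $4K_0$. Thus $\cL_0\geq\Sc_{g_0}-8K_0C_0-2\lambda$.

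Apply Lemma \ref{step} $t_*/\mu$ times, with $\mu$ small and $t_*/\mu$ an integer. By \eqref{budget}, we reach a state with
$$S(g,\cD)\geq\Sc_{g_0}-\ep+\Lambda'|dU|^2+\Phi_{t_*}.$$
At a point where $\Phi_{t_*}<\Lambda$, we have $H>0$, so $U_{(1)}>a$. We also have $|U|<\Lambda/\lambda$, so $U_{(J+1)}\leq a/2$. Hence $\Delta_JU\geq a/2$ there.
\end{proof}

\subsection{Proof of Theorem \ref{deform}}

We may assume that $\ep\leq1/2$, and it suffices to prove the theorem with loss $2\ep$. In this subsection, $K$ denotes constants depending only on $p$, $q$, $k$ and $K_0$. We use Proposition \ref{heat} with a constant $\Lambda$ of this kind, specified below, and with $\Lambda'=(3+2K_0)\rho^2$, where $\rho$ is large. Recall that $a$ and $J$ do not depend on $\rho$.

\smallskip\noindent{\em A quartic bound on the gradient.}
Repeat the construction of Step 1, now with the forms $\rho\,\omega_\alpha$ and with $h=\sinh$. Write the solutions as $\rho\sigma_\alpha$, and set $U'=U+\iota^*\sigma$. In the notation of Proposition \ref{graph},
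$$Y(u)\geq|Y|^2-|Y||\omega|\geq-\min(|\omega|,|\omega|^2/4).$$
As $h'\leq1+|h|$, this gives $2h'Y(u)+h^2\geq h^2/2-3|\omega|^2$. So the total cost is at most $\Lambda'|dU|^2$, and
$$S(\hg,\cD)\geq\Sc_{g_0}-\ep+\Lambda\one_{\{\Delta_JU<a/2\}}+G,$$
where $G=\frac12\sinh^2(\rho s)$ and $s=\max|\sigma_\alpha|$.

The $\xi_\alpha$ have bounded multiplicity, and $\sum\rho^2|\omega_\alpha+d\sigma_\alpha|^2_{\hg}\leq p$. Hence $\max_\gamma|U'_\gamma-U_\gamma|\leq Ks$, and
$$y:=\max_\gamma|dU'_\gamma|_{\hg}\leq K(1/\rho+s)\leq K(1+G)^{1/4}/\rho .$$
If $\Delta_JU'<a/4$ at a point, then either $\Delta_JU<a/2$ or $s\geq a/K$ there. In the second case $G\geq2\Lambda$ once $\rho$ is large. Thus
\begin{equation}\label{quartic}
S(\hg,\cD)\geq\Sc_{g_0}-\ep+\Lambda\one_{\{\Delta_JU'<a/4\}}+G/2 .
\end{equation}

\smallskip\noindent{\em Reduction to functions on $M$.}
Locally, $U'_{(j)}$ is a symmetric function of a bounded number of components, and it is $1$-Lipschitz for the maximum norm. Convolving this function with a symmetric kernel gives a leafwise smooth function $u_j$ on $M$, with $|u_j-U'_{(j)}|\leq a/128J$ and $|du_j|\leq y$. Let $\vartheta$ be a smooth function of $u_1-u_{J+1}$, with values in $[0,1]$, which is $1$ where $\Delta_JU'\leq a/8$ and $0$ near $\{\Delta_JU'\geq a/4\}$. Set
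$$t_j=\frac{32J}a(u_j-u_{j+1})\quad(1\leq j\leq J),\qquad t_{J+i}=3\sqrt k\,\vartheta\chi_i\quad(1\leq i\leq k).$$
Then $\max_jt_j\geq3$ everywhere. With $K_a$ denoting constants which may also depend on $a$ and $J$,
\begin{equation}\label{tcost}
\sum_j\big(|dt_j|+|dt_j|^4\big)\leq K\one_{\{\Delta_JU'<a/4\}}+K_a(y+y^4).
\end{equation}

For $j\leq J$ and $t_j(x)>1/2$, we have $U'_{(j)}>U'_{(j+1)}$ at $x$. Let $A_j(x)\subset\pi^{-1}(x)$ consist of the $j$ points at which $U'$ is largest. For $t_{J+i}(x)>1/2$, let $A_{J+i}(x)=\{s_i(x)\}$. In both cases the sets $A_j(x)$ form an open and closed subset of $\pi^{-1}\{t_j>1/2\}$. They all lie in
$$\cK=\operatorname{supp}U'\cup\bigcup_is_i(\operatorname{supp}\chi_i).$$

\smallskip\noindent{\em The last enlargement.}
The function $h_0(x)=x/(\frac14-x^2)^2$ on $(-\frac12,\frac12)$ satisfies $16\leq h_0'\leq K(1+|h_0|^{3/2})$. Let $R>0$. Starting from $(\hg,\cD)$, apply Proposition \ref{graph} successively to the closed forms $R\,dt_j$, with $h(u)=h_0(u/R)$. Set $t_j'=t_j+u/R$. Then $|t_j'-t_j|<1/2$, and the final metric is $g=\hg+R^2\sum dt_j'\otimes dt_j'$. So $|dt'_j|_g\leq1/R$.

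By Young's inequality, the $j$-th step changes $S$ by at least
$$h_0^2-2h_0'|dt_j|\geq-K\big(|dt_j|+|dt_j|^4\big),$$
independently of $R$. By \eqref{tcost}, the total cost is at most
$$K\one_{\{\Delta_JU'<a/4\}}+K_a(y+y^4).$$
We take $\Lambda$ to be this $K$, and then take $\rho$ so large that $K_a(y+y^4)\leq\ep(1+G)$. This fixes $\cK$. By \eqref{quartic}, $S(g,\cD)\geq\Sc_{g_0}-2\ep$ for every $R$.

Let $\zeta:\R\to[0,1]$ be smooth, $0$ on $(-\infty,3/2]$ and $1$ on $[2,\infty)$. Then $\sum_i\zeta(t'_i)\geq1$, and $\zeta(t'_j)$ is supported in $\{t_j\geq1\}$. The function
$$w=\sum_j\frac{\zeta(t'_j)}{\sum_i\zeta(t'_i)}\,\frac{\one_{A_j}}{\#A_j}$$
is supported in $\cK$, has fiber sums $1$, and satisfies $\sum_\gamma|dw_\gamma|_g\leq K_a/R$. Taking $R$ large proves the theorem. \qed

\subsection{Passing to the ambient manifold}\label{ambient}

Suppose now that $\Sc_{g_0}\geq2s_0>0$, and let $\cK$ be given by Theorem \ref{deform} with $\ep=s_0/2$. The set $\cK'=\{\gamma\in\cG:\cK\gamma\cap\cK\neq\emptyset\}$ is compact.

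Let $\cP$ be the space of probability measures on $\cG$ which are carried by one fiber of the range map, and for which $\gamma^{-1}\gamma'\in\cK'$ for all $\gamma,\gamma'$ in the support. Give it the weak topology. This is the Rips complex of $\cG$. It is a locally compact metrizable $\cG$-space, and the action is proper and cocompact, compare \cite{T12}. So $Z=\cP/\cG$ is a compact metrizable space. Fix a metric on it. A function $w$ as in Theorem \ref{deform} defines an equivariant map
$$\wM\to\cP,\qquad\tilde x\mapsto\sum_\gamma w(\tilde x\gamma)\,\delta_\gamma,$$
and hence a map $f_w:M\to Z$.

\begin{proposition}\label{amb}
For every $\delta'>0$ there are such a $w$, and a smooth weighted Riemannian metric $(G,\cD)$ on $M$ with $S(G,\cD)\geq s_0$, so that $f_w$ sends points at $G$-distance at most $1$ to points at distance at most $\delta'$.
\end{proposition}

\begin{proof}
Take $(g,\cD)$ and $w$ from Theorem \ref{deform}, with $\delta$ small. Two points joined by a leafwise path of length at most $2$ have lifts whose measures differ by at most $2\delta$ in total variation. Since $\cP$ is cocompact, their images in $Z$ are within $\delta'/2$ when $\delta$ is small enough. Indeed, a sequence of counterexamples could be translated into a compact subset of $\cP$, and the two sequences of measures would then have a common weak limit point.

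Fix a Riemannian metric on $T$. Through the anchor, each $\gamma\in\pi^{-1}(x)$ determines a metric $g^\nu_\gamma$ on the normal space at $x$. This metric is parallel for the Bott connection as $\gamma$ moves along its leaf. The $g^\nu_\gamma$ with $\gamma\in\cK$ are uniformly equivalent, with a constant independent of $\delta$. So $g^\nu=\sum w_\gamma g^\nu_\gamma$ satisfies $|\nabla g^\nu|=O(\delta)$. For small $\delta$, after mollifying $g$, $\beta$ and $g^\nu$, we have smooth data with
$$S(g,\cD)-\tfrac14|\nabla g^\nu|^2>s_0 .$$

Choose a complement to $TF$, and set $G_r=g\oplus r^{-2}g^\nu$. Extend $\cD$ to a weighted divergence on all vector fields of $M$, independent of $r$. Use \eqref{frame} for a frame $(e_i,re_\alpha)$, with $e_i$ tangent to $F$ and $e_\alpha$ normal. As $F$ is integrable, the only structure functions which are not $O(r)$ are the leafwise ones and $c_{i\alpha\beta}=-c_{\alpha i\beta}$. The latter are the coefficients of the Bott connection, and they contribute $-\frac14|\nabla g^\nu|^2$. Hence $S(G_r,\cD)\geq s_0$ for small $r$.

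As $r\to0$, paths of $G_r$-length at most $1$ subconverge to leafwise paths of $g$-length at most $1$. Since $f_w$ is continuous, $G=G_r$ works for small $r$.
\end{proof}

Let $\varphi$ be a map from $Z$ to a finite complex $K$. Embed $K$ in some $\R^l$, and let $N$ be a compact smooth neighborhood which retracts onto $K$. Given $\delta>0$, we can choose $\delta'$ so that $\varphi f_w$ varies by at most $\delta$ between points at distance at most $1$. Replace each coordinate $f$ of $\varphi f_w$ by $\inf_y(f(y)+\delta\,d_G(\cdot,y))$, which is $\delta$-Lipschitz and within $\delta$ of $f$, and then smooth. After renaming $\delta$, we obtain the following.

\begin{coro}\label{contract}
For every small $\delta>0$ there are $w$ and $(G,\cD)$, with $S(G,\cD)\geq s_0$, and a smooth $\delta$-Lipschitz map $f:(M,G)\to N$ within distance $\delta$ of $\varphi f_w$.
\end{coro}

If $\cG$ is torsion-free, it acts freely on $\cP$. Then $\cP\to Z$ is a principal $\cG$-bundle, and its pull-back by any $f_w$ is $\wM$. Since $Z$ is compact, its classifying map factors up to homotopy through a map $\varphi:Z\to K$ to a finite complex. So $\kappa$ factors up to homotopy as $M\xrightarrow{f}N\to B\cG$, where $N\to B\cG$ does not depend on $\delta$.

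\subsection{Proof of Theorem \ref{compress}}

We use the main theorem of \cite{O26c}, in rescaled form. For $n\geq4$ there is a constant $C_n$ with the following property. A complete connected Riemannian $n$-manifold on which $-4\Delta+\Sc\geq s_0$ as quadratic forms admits a continuous map to a simplicial complex of dimension at most $n-2$ whose fibers have diameter at most $C_n/\sqrt{s_0}$.

By \eqref{spectral}, this applies to the metrics of Corollary \ref{contract}. Pulling back the stars of a fine subdivision gives a finite open cover of $M$, of multiplicity at most $n-1$, by sets of diameter at most $1+C_n/\sqrt{s_0}$. Choose a point $x_i$ in each set. Map the nerve linearly to $\R^l$, sending the vertices to the $f(x_i)$. When $\delta$ is small, the image lies in $N$, and the composite with the canonical map from $M$ to the nerve is linearly homotopic to $f$ in $N$. So $\varphi f_w$ factors up to homotopy through a complex of dimension at most $n-2$. This proves (2).

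For (1), let $x\in H^j(B\cG)$. We identify this group with the sheaf cohomology of $\cG$, see \cite{Mo98}. The equivariant map $\wM\to\cP$ factors $\kappa$ through the groupoid $\cP\rtimes\cG$. This groupoid is proper and \'etale, so its isotropy groups are finite. In characteristic zero, the Leray spectral sequence then identifies its cohomology with the \v{C}ech cohomology of $Z$. The image of $x$ is therefore $\varphi^*x'$, for some map $\varphi$ from $Z$ to a finite complex and some class $x'$. So $\kappa^*x=(\varphi f_w)^*x'$ for every $w$. This is zero for $j\geq n-1$, by the previous paragraph. \qed

\subsection{Proof of Theorem \ref{dirac}}

The argument is a version of the families method of \cite{GL83}. Take $f:M\to N$ as above. Choose $V^\perp$ over $N$, with a Euclidean connection. Let $N'$ be the sphere bundle of $V^\perp\oplus\R$, and let $f':M'\to N'$ be its pull-back by $f$. Then $M'$ is a closed spin manifold, of dimension $n'$ say. Collapsing $N'$ to the Thom space sends $f'_*[M']\in KO_{n'}(N')$ to a representative of $[M]_V$. So it suffices to show that $f'_*[M']=0$.

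Give $M'$ the connection metric with totally geodesic fibers of radius $1/\delta$, and pull back $\beta$. The curvature of $f^*V^\perp$ is $O(\delta^2)$, so O'Neill's formula gives $S\geq s_0-O(\delta^2)$ on $M'$. The map $f'$ is $O(\delta)$-Lipschitz for a fixed metric on $N'$.

Let $N^*$ be a finite Spanier--Whitehead dual of $N'_+$, in a degree divisible by $8$. Slant product with the duality class is an isomorphism $KO_{n'}(N')\to\widetilde{KO}{}^{-n'}(N^*)$. Represent the duality class by a difference of real bundles on $N'\times N^*$, with connections along $N'$ which vary continuously over $N^*$. None of this depends on $\delta$.

By the real families index theorem \cite{AS71}, the image of $f'_*[M']$ is the difference of the indices of two families of Clifford linear Dirac operators $D$ on $M'$. These are twisted by the pull-backs of the two bundles, whose curvatures are $O(\delta^2)$. The Lichnerowicz formula, Kato's inequality and \eqref{spectral} give
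$$\|D\phi\|^2\geq\big(s_0/4-O(\delta^2)\big)\|\phi\|^2 .$$
For small $\delta$ both families are invertible, so both indices vanish. \qed

\section{Applications}\label{apps}

\subsection{Characteristic classes}

The classifying map of $F$ to Haefliger's space $B\Gamma_q$ factors through $B\cG$. Applying Theorem \ref{compress}(1) to $\cG\times\pi_1M$, and Theorem \ref{compress}(2) to $\cG$, gives the following. No spin structure is involved.

\begin{coro}
Suppose that $n\geq4$ and that $F$ has leafwise PSC. Consider the subalgebra of $H^*(M;\R)$ generated by the Pontryagin classes of the normal bundle, the secondary classes of $F$, and the classes pulled back from $B\pi_1M$. It is zero in degrees $n-1$ and $n$. In particular, the Godbillon--Vey class vanishes if $p\leq q+2$.

If $\cG$ is torsion-free, every product of Stiefel--Whitney classes of the normal bundle of degree at least $n-1$ vanishes as well.
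\end{coro}

\subsection{Spaces of leafwise PSC metrics}

Two leafwise PSC metrics are \emph{concordant} if they are joined by a leafwise PSC metric on $F\times[0,1]$ which is a product near the ends. Metrics in the same path component are concordant. The construction below is the one used in \cite[Section 7]{BH24}, where the hypothesis is that $\int_F\widehat A(TF)$ is non-zero in Haefliger cohomology. For torsion-free groupoids, Theorem \ref{dirac} lets us use the Dirac class itself, whether or not an index detects it.

\begin{coro}
Suppose that $\cG$ is torsion-free and that $[M]_V$ has infinite order. Then, for every $j\geq2$, the foliation $F\times S^{4j-1}$ of $M\times S^{4j-1}$ has infinitely many concordance classes of leafwise PSC metrics. So its space of such metrics has infinitely many path components.
\end{coro}

\begin{proof}
Carr \cite{Ca88} constructed compact spin manifolds $X_i$, $i\geq1$, with boundary $S^{4j-1}$, and PSC metrics $h_i$ on them which are products near the boundary. For $i\neq i'$, the closed manifold $X=X_i\cup-X_{i'}$ has $\widehat A(X)\neq0$. For small $c_i>0$, the metric $g_0+c_ih_i$ has PSC along $F\times X_i$.

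Suppose that the boundary metrics for $i$ and $i'$ were concordant. Gluing would give a leafwise PSC metric on $F\times X$, which is again defined by $\cG$. By Theorem \ref{dirac},
$$0=[M\times X]_V=[M]_V\cdot\alpha(X),$$
where $\alpha(X)\in KO_{4j}(\mathrm{pt})$ is the index of $X$. Since $\widehat A(X)\neq0$, this element is invertible in $KO_*(\mathrm{pt})\otimes\Q$. So $[M]_V$ would have finite order.
\end{proof}

\appendix
\section{Proof of Proposition \ref{graph}}

\noindent{\em The inequality.}
In the interior of $\{B=0\}$ there is nothing to prove. By continuity, we may work near a point where $s=|B|>0$. Set $f=1/W$ and $\varphi=s/W$, so that $f^2+\varphi^2=1$. Choose an orthonormal frame with $Y=\varphi e_1$. Then $fe_1,e_2,\dots,e_p$ is orthonormal for $g'$.

For $j,k\geq2$, set $z_j=c_{1j1}$ and $b_{jk}=c_{jk1}$, and let $A_{jk}$ be the symmetric part of $c_{1jk}$. The last two sums in \eqref{frame} contribute
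$$-|A|^2-|z|^2-\tfrac14|b|^2+\sum c_{1jk}b_{jk},$$
together with terms in which all indices are at least $2$. Passing to $g'$ multiplies $c_{1jk}$ by $f$, divides $b$ by $f$, and replaces $z_j$ by $z_j-e_j(\log f)$.

Set $y_j=-d\omega(e_1,e_j)=e_j(s)+sz_j$. Then $|d\omega|^2=|y|^2+\frac12s^2|b|^2$. The new $z$ equals $f(fz+\varphi y)$, whose squared norm is at most $f^2(|z|^2+|y|^2)$.

For a function $\phi$, set $\Xi(\phi)=2\phi e_1(\cD(\phi e_1))+(\cD(\phi e_1))^2$. Expanding shows that $\Xi(\phi)+e_1(\phi)^2$ is linear in $\phi^2$. So
$$\Xi(1)-\Xi(f)=\Xi(\varphi)+e_1(f)^2+e_1(\varphi)^2.$$
With $\mathcal N=e_1(\varphi)^2+\varphi^2|A|^2+\varphi^2|z|^2$, formula \eqref{frame} now gives
$$S(g',\cD)-S(g,\cD)\geq2Y(\cD Y)+(\cD Y)^2+\mathcal N-|y|^2-\tfrac14s^2|b|^2 .$$
On the other hand, $|\nabla_{e_1}e_1|=|z|$, $\lan\nabla_{e_j}e_1,e_k\ran=-A_{jk}-\frac12b_{jk}$, and $e_j(\varphi)=f^3(y_j-sz_j)$. Hence
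$$|\nabla Y|^2\leq3\mathcal N+2|y|^2+\tfrac14s^2|b|^2,$$
and the inequality follows.

\smallskip\noindent{\em Existence on a leaf.}
The leaves have uniformly bounded geometry. On a leaf $L$ we use the method of continuity for the forms $t\omega$, $0\leq t\leq1$. We work in the open set $\{\sup|u|<r\}$ of the space of bounded $C^{2,\alpha}$ functions. At $t=0$ we have the solution $u=0$.

The linearized operator is uniformly elliptic, and its zero-th order coefficient is at most $-\inf h'$. So it is invertible, by the maximum principle and Schauder estimates on an exhaustion of $L$. This gives openness. Each solution has bounded derivatives of all orders, so the Omori--Yau maximum principle applies to it.

For closedness we need a priori bounds. Below, $K$ depends on the data, but not on $t$ or $L$, and we write $\omega$ for $t\omega$. At almost extremal points of $u$, the equation gives $|h(u)|\leq K$. So $u$ stays in a compact subinterval of $(-r,r)$.

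Next, $dB=d\omega$ gives
$$\nabla_YY=g'^{-1}d\log W+g^{-1}(i_Yd\omega)/W.$$
Insert this in \eqref{bochner}, with $X=Y$, and evaluate along an Omori--Yau sequence for $\sup\log W$. Along it, $\cD(g'^{-1}d\log W)\leq o(1)$, and the skew part of $\nabla Y$ is at most $K+o(1)$. Therefore
$$o(1)\geq h'(u)Y(u)+|\nabla Y|^2-K(1+|\nabla Y|).$$
Since $Y(u)\geq W-1-|\omega|$, we get $W\leq K$. The equation is now uniformly elliptic. The interior H\"older gradient estimate and Schauder theory \cite[Chapters 13 and 6]{GT} bound all derivatives of $u$, uniformly in $t$ and $L$. This gives closedness, and so a solution on each leaf.

\smallskip\noindent{\em Continuity on $M$.}
Let $u^*$ and $u_*$ be the upper and lower semicontinuous envelopes on $M$ of the resulting function $u$. Let $x$ be a maximum point of $u^*-u_*$. Limits along suitable sequences of plaques give solutions $u^+\leq u^*$ and $u^-\geq u_*$ on the plaque through $x$, with equality at $x$.

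Then $u^+-u^-$ has a maximum at $x$. Ellipticity gives $h(u^+(x))\leq h(u^-(x))$, so $u^*=u_*$ on $M$. Thus $u$ is continuous. Its leafwise derivatives are then continuous too, by the uniform bounds and the Arzel\`a--Ascoli theorem. \qed

\end{document}
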